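# On the Malle conjecture and the Grunwald problem for solvable groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a finite solvable group. We show that the Frobenius classes of a Galois extension of group $G$ can be imposed at any finite set $S$ of primes not dividing $|G|$, with a discriminant polynomial in $2^{|S|}$ and in the *logarithm* of the product of these primes. Both dependences are optimal. Over $\mathbb Q$, this yields a power of $y$ extensions of discriminant at most $y$ with any given unramified behavior at the primes $p\le c\log y\log\log y$ not dividing $|G|$. No range of larger order is possible. The analytic input is the recent zero-free half-plane for Dedekind zeta functions. The algebraic tool is a self-twisted group extension, which removes the obstructions to embedding problems without changing the local conditions.

## 1. Main results

How large must the discriminant of a Galois extension of group $G$ be, if its Frobenius classes are imposed at many primes? Dèbes [Dè] obtained an upper bound when $G$ is a regular Galois group over $\mathbb Q$, and asked whether some group violates it. We find the true order of magnitude for all solvable groups, which are not known in general to be regular. The counting statement is in §1.2, its optimality is discussed in §1.3, and the method is outlined in §1.4.

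### 1.1. The Malle conjecture and the Grunwald problem

Write $N(G,y)$ for the number of Galois extensions $E/\mathbb Q$ of group $G\neq1$ with $|d_E|\le y$. Malle [Ma] predicts that $N(G,y)\gg y^{a(G)}$, where $a(G)^{-1}=|G|(1-1/\ell_0)$ and $\ell_0$ is the least prime dividing $|G|$. This is known for nilpotent groups [KM]. For solvable groups, Alberts [Al] proved a lower bound by a power of $y$.

A *Frobenius data* $\mathcal F$ on a finite set $S$ of primes assigns to each $p\in S$ a non-empty union $\mathcal F_p$ of conjugacy classes of $G$. Let $N(G,y,\mathcal F)$ count those of the extensions above that are unramified at every $p\in S$, with Frobenius in $\mathcal F_p$. For a regular Galois group $G$, Dèbes proved that
$$N(G,y,\mathcal F)\ge y^{(1-1/|G|)/\delta}$$
for large $y$ and all data on the primes $p_0(G)<p\le(\log y)/\delta$. Here $\delta$ is any number larger than the degree of the discriminant of a polynomial realizing $G$ regularly.

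For solvable groups, the existence of even one extension with given Frobenius data is a difficult case of the Grunwald problem. It is due to Neukirch [Ne] for groups of odd order and to Harpaz and Wittenberg [HW] for supersolvable groups. Demeio [Dm] recently settled the general case, allowing ramified conditions as well. These theorems do not bound the discriminant. Effective results for cyclic groups are in [Wa].

### 1.2. Statement of the main result

Let $G\ne1$ be solvable, and let $\ell_1$ be the least prime such that $G$ has a non-trivial normal $\ell_1$-subgroup. Set $\alpha(G)^{-1}=|G|(1-1/\ell_1)$.

**Theorem 1.1.** *Let $G\neq 1$ be a finite solvable group and $\varepsilon>0$. There is $c>0$ such that, for all large $y$ and every Frobenius data $\mathcal F$ on*
$$\{p\le c\log y\,\log\log y,\ \ p\nmid |G|\},$$
*we have $N(G,y,\mathcal F)\ge y^{\alpha(G)-\varepsilon}$.*

We always have $\alpha(G)>1/|G|\ge a(G)/2$. If $\ell_1=\ell_0$, for instance if $G$ is nilpotent, then $\alpha(G)$ is Malle's exponent. We do not reach $a(G)$ in the other cases.

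Theorem 1.1 follows from theorem 2.3, which bounds the least solution of an unramified Grunwald problem over any number field.

### 1.3. On the local conditions

(a) The range of primes in theorem 1.1 is optimal up to the value of $c$ (proposition 2.5).

(b) Following [Dè], write $\mathrm{tch}(G)\le\lambda$ if, apart from finitely many primes, every Frobenius data on the primes $p\le x$ is realized by an extension with $\log|d_E|\ll x^\lambda$. Dèbes showed that regular Galois groups satisfy $\mathrm{tch}(G)\le1$. Thus a group violating this inequality would disprove the regular inverse Galois problem. No solvable group does.

**Corollary 1.2.** *Let $G\ne1$ be solvable. Let $D_G(x)$ be the least $y$ such that $N(G,y,\mathcal F)>0$ for every Frobenius data on the primes $p\le x$, $p\nmid|G|$. Then*
$$\log D_G(x)\asymp_G x/\log x\qquad(x\to\infty).$$
*In particular the Tchebotarev exponent of $G$ is exactly $1$.*

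(c) The extensions in theorem 2.3 are totally split at the primes dividing $|G|$. Hence, for each solvable $G\ne1$, there are infinitely many $E/\mathbb Q$ of group $G$ in which *all* primes up to $c\log|d_E|\log\log|d_E|$ split completely.

(d) At the other extreme, the Frobenius class at a single large prime $p$ can be imposed with $|d_E|\le(\log p)^{C}$. This too is optimal up to the value of $C$.

### 1.4. Role of the self-twisted extension

We climb a chief series of $G$ using extensions that satisfy the classical condition of Scholz and Reichardt. Such an extension has an invariant, which is a character of a finite subgroup of a third cohomology group. When the invariant vanishes, the extension lifts to the next level with any unramified local behavior. The difficulty is to make the invariant of the lift vanish again. Shafarevich's shrinking procedure does not preserve non-trivial Frobenius conditions.

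We instead take many lifts with the same invariant and twist them all by one cocycle, trivial at the given primes. The resulting invariants cannot be computed individually, but their differences can. We arrange the differences so that one of the twisted lifts must have invariant zero. The group carrying this construction is the *self-twisted extension* of §3.4, named by analogy with the self-twisted cover of [Dè]. The Tchebotarev theorem is used a bounded number of times, whatever $S$ is, and this gives the bound.

Several ideas come from elsewhere.

- The invariant is a variant of Kim's arithmetic Chern–Simons invariant [CK]; see also [SW].
- The device of two or three primes with equal symbols in lemma 4.1 is Shafarevich's; see [NSW, ch. IX].
- Forcing an obstruction to vanish somewhere in a family, by prescribing its variation, is the strategy of Demeio [Dm], after Smith [Sm]. Demeio uses third differences along a fibration over a torus. Here first differences suffice, and no result of [Dm] is used.
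- The passage from one extension to many in §2.3 follows [KM] and [Al].

## 2. The precise version of the result

### 2.1. Basics

Let $k$ be a number field and $\Pi$ its absolute Galois group. Fix a decomposition group $\Pi_v$ at each place $v$. We use the following theorem.

**Theorem 2.1** ([Li, corollary 19.2]). *There is an absolute constant $\sigma_0<1$ such that no Dedekind zeta function vanishes in $\operatorname{Re}s>\sigma_0$.*

It extends the quasi-Riemann hypothesis of [OA], and is also announced in [CT] with $\sigma_0=31/32$. These sources are recent preprints. We use theorem 2.1 only through the next lemma. With the ordinary Tchebotarev theorem in its place, our proof still gives all of theorem 2.3 except the bound on the discriminant.

**Lemma 2.2.** *There is $A=A(k)$ with the following property. If $L/k$ is Galois of degree $n$ and $x\ge(2+\log|d_L|)^A$, then each conjugacy class of $\mathrm{Gal}(L/k)$ is the Frobenius class of at least $x/(3n\log x)$ unramified primes of norm at most $x$.*

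*Proof.* Apply the explicit formula [LO, theorem 7.1], truncated at height $x$. The non-trivial zeros of $\zeta_L$ have real part in $[1-\sigma_0,\sigma_0]$. The number of them with ordinate in $[t,t+1]$ is $O(\log|d_L|+[L:\mathbb Q]\log(|t|+2))$. Also $[L:\mathbb Q]\ll1+\log|d_L|$ by Minkowski's bound. So the Chebyshev function of a class $\mathcal C$ satisfies
$$\psi_{\mathcal C}(x)=|\mathcal C|\,x/n+O\big(x^{\sigma_0}(\log x)^2(1+\log|d_L|)\big).$$
Proper prime powers contribute $O_k(\sqrt x\log x)$, and the lemma follows. ∎

We also use Poitou–Tate duality [Mi, I §4]. Let $V$ be a finite $\Pi$-module with Cartier dual $V^\vee$. Let $T$ be a finite set of places containing the archimedean ones, those dividing $|V|$, and those where $V$ ramifies. Let $Y_T\subset H^1(k,V^\vee)$ be the group of classes unramified outside $T$.

**(PT)** *Let $\xi_v\in H^1(k_v,V)$ be unramified for almost all $v$, and suppose that $\sum_v\mathrm{inv}_v(\xi_v\cup\psi)=0$ for all $\psi\in Y_T$. Then there is $x\in H^1(k,V)$ such that $x_v=\xi_v$ for $v\in T$, and $x_v-\xi_v$ is unramified for $v\notin T$.*

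### 2.2. Statement

Fix a solvable group $G\ne1$. Call a place of $k$ *bad* if it is archimedean or divides $|G|$, and *good* otherwise. For a finite set $S$ of good primes, put
$$Z=2^{|S|}\Big(2+\sum_{v\in S}\log \mathrm Nv\Big).$$

**Theorem 2.3.** *There is $C=C(G,k)$ with the following property. For every such $S$ and all elements $g_v\in G$ $(v\in S)$, there is a Galois extension $E/k$ of group $G$ such that*

1. *each $v\in S$ is unramified in $E$, with Frobenius conjugate to $g_v$;*
2. *the bad places split completely in $E$, and at most $C$ primes ramify;*
3. *$|d_E|\le Z^C$.*

From now on, *bounded* means bounded in terms of $G$ and $k$. A number, or the norm of a prime, is *small* if it is at most a bounded power of $Z$. Call a pair $(K,T)$ *admissible* if

- $T$ consists of $S$, the bad places, and a bounded number of small primes;
- $K/k$ is Galois of bounded degree and unramified outside $T\setminus S$.

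Given a bounded integer $e$, let $K_T$ be the maximal abelian extension of $K$ of exponent dividing $e$ that is unramified outside $T$. It is Galois over $k$.

**Lemma 2.4.** *If $(K,T)$ is admissible, then $[K_T:k]$ and $\log|d_{K_T}|$ are small. Every element of $\mathrm{Gal}(K_T/K)$ is the Frobenius of a prime of $K$ lying over a small prime $q\notin T$ that splits completely in $K$.*

*Proof.* The discriminant of $K$ is small, hence so is its class number $h_K$. By class field theory $[K_T:K]\le h_KB^{|T|}$ with $B$ bounded, and this is small. By [Se, §1.3],
$$\log|d_{K_T}|\ll_k [K_T:k]\Big(1+\log[K_T:k]+\sum_{v\in T,\ v\nmid\infty}\log \mathrm Nv\Big),$$
which is small too. Now apply lemma 2.2 with $x$ small, but large enough to provide more than $|T|$ primes. ∎

### 2.3. Proof of theorem 1.1 assuming theorem 2.3

Take $k=\mathbb Q$, and let $S$ be the set of primes in theorem 1.1. For large $y$ we have $Z\le y^{2c}$. Theorem 2.3 gives $E$ and an epimorphism $\rho:\Pi\to G$ with the required Frobenius classes.

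Let $V$ be a minimal normal subgroup of $G$ of exponent $e=\ell_1$. Put $K=E(\mu_e)$, and let $T$ consist of $S$, the bad places, and the primes ramified in $E$.

Let $q\notin T$ split completely in $K_T$. Every class in $Y_T$ is trivial at $q$. So (PT) gives a cocycle $x_q$ with values in $V$ that is locally trivial on $T$ and, outside $T$, is ramified exactly at $q$.

The homomorphism $x_q\rho$ has the same local behavior as $\rho$ on $T$. Its image maps onto $G/V$ and meets $V$ non-trivially, so it is all of $G$. The corresponding field has absolute discriminant $|d_E|\,q^{1/\alpha(G)}$. In particular, distinct $q$ give distinct fields.

Put $Y=(y/|d_E|)^{\alpha(G)}$. If $c$ is small enough, lemmas 2.2 and 2.4 provide at least
$$\frac{Y}{3[K_T:\mathbb Q]\log Y}-|T|\ \ge\ y^{\alpha(G)-\varepsilon}$$
such primes $q\le Y$. ∎

### 2.4. Optimality

**Proposition 2.5.** *Let $k=\mathbb Q$.*

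(a) *If every Frobenius data on $S$ is realized with $|d_E|\le y$, then $2^{|S|}\ll_G y^{(|G|+2)/4}$.*

(b) *There are $c>0$ and infinitely many primes $p$ such that $p$ splits completely in every extension of group $G$ with $|d_E|\le(\log p)^c$.*

*Proof.* Schmidt's bound [Sc] gives $N(G,y)\ll y^{(|G|+2)/4}$. There are at least $2^{|S|}$ ways to choose one class at each prime of $S$, and one field realizes at most $|\mathrm{Aut}\,G|$ of them. This proves (a).

Let $L$ be the compositum of the fields counted by $N=N(G,y)$. Then $\log|d_L|\le|G|^NN\log y$. Lemma 2.2 gives a prime $p\nmid|G|$, totally split in $L$, with $\log p\ll y^{(|G|+2)/4}$. By theorem 2.3, $p\to\infty$ with $y$. This proves (b). ∎

Corollary 1.2 follows from theorem 2.3, proposition 2.5(a) and the prime number theorem.

## 3. The self-twisted extension

Let $\mu$ be the group of roots of unity of order dividing a power of $|G|$, written additively. Put $\Gamma=\mathrm{Gal}(k(\mu)/k)$, an open subgroup of $\prod_{p\mid|G|}\mathbb Z_p^\times$, and let $\chi:\Pi\to\Gamma$ be the natural map. For a profinite group $X$, the group $X\times\Gamma$ acts on $\mu$ through $\Gamma$. All cochains are continuous and normalized.

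The letter $m$ denotes a large power of $|G|$. It will be subject to finitely many lower bounds, each depending only on $G$ and $k$. To begin with, we require that $\Gamma$ contain $\Gamma(m)=\prod_{p\mid |G|}(1+m\mathbb Z_p)$, and that $4\mid m$ if $|G|$ is even. Put $\Gamma_m=\Gamma/\Gamma(m)$.

We have $H^0(\Gamma(m),\mu)=\mu_m$. Also $H^i(\Gamma(m),\mu)=0$ for $i>0$, because $\mu$ is divisible and $1+m\mathbb Z_p\simeq\mathbb Z_p$ acts non-trivially on its $p$-part. Hence $H^3(X\times\Gamma,\mu)$ is finite when $X$ is finite.

Let $\mathcal H(X)\subset H^3(X\times\Gamma,\mu)$ be the group of classes that vanish on $F\times\Gamma$ for every homomorphism $F\to X$ with $F$ free profinite of finite rank. It suffices to test this on one epimorphism $F\to X$.

### 3.1. Scholz homomorphisms and their invariant

**Definition 3.1.** Let $X$ be a finite group with $\exp(X)^2\mid m$. A *Scholz homomorphism* is a homomorphism $\rho:\Pi\to X$, together with a finite set $\Sigma$ of primes of norm $\equiv1\bmod m^2$ and epimorphisms $t_v:\Pi_v\to\mathbb Z/m$ for $v\in\Sigma$, such that

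- $\rho$ is trivial on $\Pi_v$ for bad $v$;
- $\rho|_{\Pi_v}$ factors through $t_v$ for $v\in\Sigma$;
- $\rho$ is unramified outside $\Sigma$.

For a good prime $v$, put $P_v=\mathbb Z/m\times\Gamma(m)$ if $v\in\Sigma$. Otherwise let $P_v=\widehat{\mathbb Z}$ be the unramified quotient of $\Pi_v$. The restriction of $(\rho,\chi)$ to $\Pi_v$ factors as $\Pi_v\to P_v\to X\times\Gamma$.

**Lemma 3.2.** *The maps $H^3(X\times\Gamma,\mu)\to H^3(P_v,\mu)$ and $H^2(P_v,\mu)\to H^2(\Pi_v,\mu)$ are zero.*

*Proof.* This is clear if $P_v=\widehat{\mathbb Z}$. Otherwise $H^i(P_v,\mu)=H^i(\mathbb Z/m,\mu_m)$. The first map factors through the inflation $H^3(\mathbb Z/o,\mu_m)\to H^3(\mathbb Z/m,\mu_m)$, where $o=|\rho(\Pi_v)|$. This inflation is multiplication by $m/o$ on $\mu_o$, which is zero since $o^2\mid m$. The image of the second map consists of cyclic algebras $(t_v,\zeta)$ with $\zeta\in\mu_m$. They split, because $\zeta$ is an $m$-th power in $k_v$. ∎

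Let $\omega\in\mathcal H(X)$, and represent it by a cocycle vanishing identically on $\Gamma$. Its pull-back to $\Pi$ is zero at the real places, so it is a coboundary $dB$ [Mi, I 4.10]. For bad $v$, put $s_v=0$. For good $v$, let $s_v$ be the pull-back to $\Pi_v$ of a $2$-cochain on $P_v$ whose coboundary is $\omega|_{P_v}$. Define
$$I(\rho,\omega)=\sum_v\mathrm{inv}_v(s_v-B|_{\Pi_v})\in\mathbb Q/\mathbb Z .$$

Almost all terms vanish, since $B$ factors through a finite quotient of $\Pi$. The sum does not depend on the $s_v$, by lemma 3.2, or on $B$, by the reciprocity law. Two representatives of $\omega$ as above differ by some $d\eta$ with $\eta|_\Gamma$ a cocycle. After subtracting the inflation of that cocycle, we may assume $\eta|_\Gamma=0$. Adding the pull-back of $\eta$ to $B$ and to each $s_v$ then shows that $I$ depends only on the class $\omega$.

Thus $I(\rho,\cdot)$ is a character of $\mathcal H(X)$. It is functorial: $I(f\rho,\omega)=I(\rho,f^*\omega)$. It does not change if we add to $\Sigma$ a prime at which $\rho$ is trivial, since we can take $s_v=0$ there.

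We call $\rho$ *unobstructed* if $I(\rho,\cdot)=0$ and the map $\Pi\to X\times\Gamma_{m^2}$ is onto.

### 3.2. The leading term of a 3-cocycle

Let $\ell$ be a prime dividing $|G|$. For a free $\mathbb Z_\ell$-module $M$ of finite rank acting trivially on $\mu$, antisymmetrization identifies $H^j(M,\mu)$ with $\mathrm{Hom}(\Lambda^jM,\mu)$ for $j\ge1$. For $j=2$ the same holds for finite abelian $\ell$-groups. We call the image of a $2$-cocycle its *form*.

For an element $g$ of a group acting on $\mu$, define
$$(h_gz)(x_1,\dots,x_j)=\sum_{i=0}^j(-1)^iz(x_1,\dots,x_i,\,g,\,g^{-1}x_{i+1}g,\dots,g^{-1}x_jg).$$
This is the usual homotopy for the conjugation action on cochains:
$$dh_g+h_gd=g-1.\tag{1}$$

Suppose that $M$ is a normal subgroup with quotient $Q$, and that $\Omega$ is a $3$-cocycle vanishing identically on $M$. By (1), $h_g\Omega|_M$ is a $2$-cocycle. Let $\theta(g)$ be its form. Then $\theta$ is a $1$-cocycle of $Q$. Up to sign, its class is the component of $\Omega$ in
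$$E_\infty^{1,2}\subset H^1(Q,\mathrm{Hom}(\Lambda^2M,\mu))$$
for the Hochschild–Serre spectral sequence [HS, ch. II]. We call this class the *leading term* of $\Omega$.

### 3.3. The universal extension

Let $F\to H$ be an epimorphism from a free profinite group of finite rank onto a finite group, with kernel $R$. Let $M$ be the maximal abelian pro-$\ell$ quotient of $R$. We obtain an extension
$$1\to M\to\mathcal G\to H\to1,\qquad \mathcal G=F/\ker(R\to M).$$
For a power $e>1$ of $\ell$, put $\mathcal G_e=\mathcal G/eM$.

**Lemma 3.3.**

(a) *A class in $\mathcal H(\mathcal G)$ that vanishes on $M$ and has leading term zero is inflated from $\mathcal H(H)$.*

(b) *The group $\mathrm{Hom}(\Lambda^2M,\mu)^{H\times\Gamma}$ is finite, and each of its elements is the restriction of a class in $H^2(\mathcal G\times\Gamma,\mu)$.*

(c) *If $\ell=2$, every involution of $\mathcal G_e$ has trivial image in $H$.*

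*Proof.* In (a) and (b), only the $\ell$-part of $\mu$ matters. Compare the spectral sequences of $\mathcal G\times\Gamma$ and $F\times\Gamma$ over $H\times\Gamma$. At $E_2$, the map from the first to the second is bijective on rows $0$ and $1$. The higher rows of the second vanish, as $R$ is free.

It follows that $d_2$ vanishes on row $2$ of the first sequence. Hence the map is still bijective on rows $0$ and $1$ at $E_3$, and so $d_3$ vanishes on row $2$ as well. This proves the second assertion of (b). The first holds because invariant forms take values in $\mu^\Gamma$.

Moreover $E_\infty^{2,1}=E_3^{2,1}$ in both sequences. So a class as in (a) has no component in $E_\infty^{2,1}$ and is inflated from $H\times\Gamma$. The class it comes from vanishes on $F\times\Gamma$, and therefore lies in $\mathcal H(H)$.

For (c), let $\sigma\in H$ be an involution. The preimage of $\langle\sigma\rangle$ in $F$ is free, so its map onto $\mathbb Z/2$ lifts to $\mathbb Z/4$. This lift factors through the preimage of $\langle\sigma\rangle$ in $\mathcal G_e$. Hence every lift of $\sigma$ has order at least $4$. ∎

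Call an element $\sigma$ of a finite group *exceptional* if $\sigma=1$, or if $\ell=2$ and $\sigma^2=1$. By (c), the exceptional elements of any finite group mapping to $\mathcal G_e$ act trivially on $M$.

### 3.4. The self-twisted extension

Let $H'\to H$ be an epimorphism of finite groups whose kernel is an abelian $\ell$-group. Choose $F$ mapping onto $H'$. Then $H'$ is a quotient of $\mathcal G$.

Put $\mathcal H=\mathcal H(H')$. Let $\mathcal H_1\subset\mathcal H$ be the subgroup of classes that vanish on $M$, and let $n=[\mathcal H:\mathcal H_1]$. Write $\mathcal G^{[n]}$ for the $n$-fold fiber power of $\mathcal G$ over $H$, and put $Q=\mathcal G^{[n]}\times\Gamma$.

The *self-twisted extension* is $M\rtimes Q$. It has $2n$ maps to $\mathcal G\times\Gamma$:
$$p_i(u;g_1,\dots,g_n,\gamma)=(g_i,\gamma),\qquad p_i'(u;g_1,\dots,g_n,\gamma)=(ug_i,\gamma).$$

Let $\mathcal A$ be the finite group of tuples $\boldsymbol\omega=(\omega_i)\in\mathcal H^n$ with $\sum\omega_i\in\mathcal H_1$. For $\boldsymbol\omega\in\mathcal A$, the class
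$$\Omega=\sum_i\big(p_i'^*\omega_i-p_i^*\omega_i\big)\in H^3(M\rtimes Q,\mu)$$
vanishes on $M$ and on $Q$. Represent it by a cocycle vanishing identically on $M$ and on $\Gamma$. Let $\theta$ be the associated $1$-cocycle of $Q$, as in §3.2.

**Lemma 3.4.** *If $\theta$ is a coboundary, then every $\omega_i$ lies in $\mathcal H_1$, and the pull-back of $\sum\omega_i$ to $\mathcal G\times\Gamma$ is inflated from $\mathcal H(H)$.*

*Proof.* The subgroup $M^n\subset Q$ acts trivially on $M$ and on $\mu$, so $\theta$ vanishes on it. By the definition of $h_g$,
$$\theta(u_1,\dots,u_n)(u\wedge u')=\sum_i\omega_i|_M(u_i\wedge u\wedge u').$$
Hence $\omega_i|_M=0$ for each $i$. By naturality, the leading term of $\Omega$ is then the inflation, from $H\times\Gamma$ to $Q$, of the leading term of $\sum\omega_i$. Inflation is injective on $H^1$, so lemma 3.3(a) applies. ∎

Fix a basis $w_1,\dots,w_r$ of $M$. Consider a finite quotient $Q_0=Q/Q^0$ through which the map $Q\to\mathcal G_\ell$ induced by $p_1$ factors. Let $\mathbf L=\mathbb Z_\ell[Q_0]^r$, with basis $b_1,\dots,b_r$, and map it onto $M$ by $b_i\mapsto w_i$.

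**Lemma 3.5.** *If $Q^0$ is small enough, then for each $\boldsymbol\omega\in\mathcal A$ there is a $2$-cochain $\beta$ on $\mathbf L\rtimes Q$ such that*

1. *$d\beta$ is the pull-back of $\Omega$, and $\beta$ vanishes on $\Gamma$;*
2. *the form $\varphi$ of the cocycle $\beta|_{\mathbf L}$ satisfies $g\varphi-\varphi=\theta(g)$ for $g\in Q$;*
3. *$\varphi(gb_i\wedge g\sigma b_i)=0$ for all $i$, all $g$, and all exceptional $\sigma\in Q_0$.*

*Proof.* Take $Q^0$ such that $\theta$ vanishes on it. The module $\Lambda^2\mathbf L$ is a sum of modules induced from the stabilizers of pairs $\{b_i,\sigma b_j\}$. By Shapiro's lemma, the leading term of the pull-back of $\Omega$ is detected by restricting $\theta$ to these stabilizers and evaluating at $b_i\wedge\sigma b_j$.

The stabilizer is $Q^0$, unless $i=j$ and $\sigma$ is an involution. In that case it contains $Q^0$ with index $2$. If $\ell$ is odd, restriction to $Q^0$ is then injective. If $\ell=2$, then $b_i\wedge\sigma b_i$ maps to $w_i\wedge w_i=0$. So the leading term vanishes.

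The component in $E_\infty^{2,1}$ is represented by an element of $H^2(Q,\mathrm{Hom}(\mathbf L,\mu))=H^2(Q^0,\mu)^r$. Shrinking $Q^0$ acts on this group by restriction, and so eventually kills the element. The class is then inflated from $Q$. It is zero, because $\Omega$ vanishes on $Q$. This gives a cochain $\beta$ with the required coboundary, and assertion 2 follows from (1).

The elements in assertion 3 span a $Q$-stable direct summand of $\Lambda^2\mathbf L$, which maps to zero in $\Lambda^2M$. By assertion 2, the restriction of $\varphi$ to this summand is $Q$-invariant. Extend it by zero on the other basis vectors, obtaining an invariant form $\varphi_0$.

The group $Q$ acts on the free pro-$\ell$ group of class $2$ with generators $gb_i$ ($g\in Q_0$). The semidirect product is an extension of $\mathbf L\rtimes Q$ by $\Lambda^2\mathbf L$. Pushing it out along $\varphi_0$ gives a $2$-cocycle whose form on $\mathbf L$ is $\varphi_0$. Subtract this cocycle from $\beta$. Finally subtract the inflation of the cocycle $\beta|_\Gamma$. ∎

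## 4. Proof of theorem 2.3

In this section $e$ is a bounded power of $\ell$ dividing $m$. We fix a primitive $e$-th root of unity and use it to identify $\mu_e$ with $\mathbb Z/e$ and with $\frac1e\mathbb Z/\mathbb Z$. Over a field containing $\mu_e$, let $\kappa_a$ be the Kummer character of $a$, with values in $\mathbb Z/e$.

At a prime of norm $\equiv1\bmod m^2$, let $\kappa$ denote the Kummer character of a uniformizer. Let $\mathrm{ur}$ be the unramified character sending Frobenius to $1$. Then $\kappa\cup\kappa=\mathrm{ur}\cup\mathrm{ur}=0$ and $\mathrm{inv}(\kappa\cup\mathrm{ur})=\pm1/e$, with a universal sign.

A $2$-cocycle $z$ with form $\varphi$ on a finite free $\mathbb Z/e$-module differs from a bilinear map by a coboundary. So, if $m$ is large in terms of $z$,
$$\mathrm{inv}\big((\kappa\, u+\mathrm{ur}\,u')^*z\big)=\pm\varphi(u\wedge u').\tag{2}$$

### 4.1. First part: prescribing power residue symbols

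Let $(K,T)$ be admissible, with $\mu_{m^2}\subset K$, and put $\Delta=\mathrm{Gal}(K/k)$. Let $T_K$ be the set of good primes of $K$ above $T$.

If $\mathfrak p$ is good and $e\mid v_{\mathfrak p}(a)$, let $[a,\mathfrak p]\in\mathbb Z/e$ be the power residue symbol. It satisfies $[\sigma a,\sigma\mathfrak p]=\chi(\sigma)[a,\mathfrak p]$. Let $\tau_{\mathfrak p}$ be an inertia element with $\kappa_a(\tau_{\mathfrak p})=v_{\mathfrak p}(a)$ for all $a$. For a function $D:\Delta\to\mathbb Z/e$, put
$$D^*(\sigma)=\chi(\sigma)^{-1}D(\sigma^{-1}).$$

Set $\nu=3$ if $\ell=2$, and $\nu=2$ otherwise. By *new primes* we mean primes of $K$ lying over distinct small primes of $k$, outside $T$, that split completely in $K$.

**Lemma 4.1.** *Let $\gamma:T_K\to\mathbb Z/e$ be arbitrary. Let $D:\Delta\to\mathbb Z/e$ agree with $D^*$ on the non-exceptional elements. There are $a\in K^\times$ and new primes $\mathfrak q_1,\dots,\mathfrak q_\nu$ such that*

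1. *modulo $e$, the valuation of $a$ is $1$ at the $\mathfrak q_s$ and $0$ elsewhere;*
2. *$a$ is an $e$-th power at the bad places, and $[a,\mathfrak p]=\gamma(\mathfrak p)$ on $T_K$;*
3. *$[a,\sigma^{-1}\mathfrak q_s]=D(\sigma)$ for all $s$ and all non-exceptional $\sigma$;*
4. *each $\mathfrak q_s$ has Frobenius $\nu^{-1}\sum_{\mathfrak p}\gamma(\mathfrak p)\tau_{\mathfrak p}$ in $\mathrm{Gal}(K_T/K)$.*

*Proof.* Given $\gamma_0:T_K\to\mathbb Z/e$, lemma 2.4 provides a new prime $\mathfrak q$ with Frobenius $\sum\gamma_0(\mathfrak p)\tau_{\mathfrak p}$. Consider the idele that is a uniformizer at $\mathfrak q$, a unit of symbol $\gamma_0(\mathfrak p)$ at each $\mathfrak p\in T_K$, and $1$ elsewhere. By the formula for the tame Hilbert symbol, its image in $\mathrm{Gal}(K_T/K)$ is trivial.

By class field theory, this idele agrees with some $\pi\in K^\times$, up to $e$-th powers and units outside $T$. Thus $\pi$ satisfies assertions 1 and 2 for the single prime $\mathfrak q$ and the function $\gamma_0$.

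Construct successively pairs $(\pi_1,\mathfrak q_1),(\pi_2,\mathfrak q_2),\dots$ in this way, with $\gamma_0=\nu^{-1}\gamma$ on $T_K$. At each step, add the primes already used to $T$. Put $A_{ij}(\sigma)=[\pi_j,\sigma^{-1}\mathfrak q_i]$, for non-exceptional $\sigma$. When choosing $\pi_j$, we may prescribe $A_{ij}$ freely for all $i<j$. Hilbert reciprocity gives $A_{ji}=A_{ij}^*$. The functions $D_i=A_{ii}$ are not under our control, but they satisfy $D_i=D_i^*$.

If $\ell$ is odd, prescribe $A_{ij}=D-D_i$. After a bounded number of steps we find $i<j$ with $D_i=D_j$. Take $a=\pi_i\pi_j$.

If $\ell=2$, no non-exceptional element equals its inverse. So for each $D'=D'^*$ we can fix a function $B(D')$ with $B(D')+B(D')^*=D-D'$. Prescribe $A_{ij}=B(D_i)$ if $i$ is the last index before $j$ at which the value $D_i$ occurs. Otherwise prescribe $A_{ij}=B(D_i)^*$.

After a bounded number of steps, some value $D'$ has three consecutive occurrences $i<j<l$. With $B=B(D')$, the corresponding matrix is
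$$\begin{pmatrix}D'&B&B^*\\B^*&D'&B\\B&B^*&D'\end{pmatrix}.$$
Each row has sum $D$. Take $a=\pi_i\pi_j\pi_l$. ∎

Let $L=(\mathbb Z/e)[\Delta]^r$, with $r$ bounded and basis $b_1,\dots,b_r$. Let $\Phi$ be the group of forms $\Lambda^2L\to\mu_e$ that vanish on all $gb_i\wedge g\sigma b_i$ with $\sigma$ exceptional. For $\varphi\in\Phi$ and $\lambda=(\lambda_i)\in L^r$, put
$$\varphi[\lambda]=\sum_i\varphi(b_i\wedge\lambda_i).$$
Call $\lambda$ *symmetric* if $\varphi[\lambda]=0$ for all $\varphi\in\Phi^\Delta$.

**Proposition 4.2.** *Let $\lambda$ be symmetric, and let $\gamma_1,\dots,\gamma_r:T_K\to\mathbb Z/e$ be arbitrary. There are $\xi\in H^1(k,L)$ and new primes $\mathfrak q_{is}$ $(i\le r,\ s\le\nu)$ with the following properties.*

1. *Outside $T$, the class $\xi$ ramifies only below the $\mathfrak q_{is}$. It is trivial at the bad places, and at each $v\in T$ above which all the $\gamma_j$ vanish.*
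2. *If $\mathfrak p\in T_K$ lies over a prime that splits completely in $K$, then $\xi=\mathrm{ur}\cdot\sum_{j,\sigma}\gamma_j(\sigma^{-1}\mathfrak p)\,\sigma b_j$ at $\mathfrak p$.*
3. *At $\mathfrak q_{is}$ we have $\xi=\kappa\, b_i+\mathrm{ur}\,(\lambda_i+\lambda_{is}')$, where $\lambda'_{is}$ is a combination of the $\sigma b_i$ with $\sigma$ exceptional.*
4. *The Frobenius of $\mathfrak q_{is}$ in $\mathrm{Gal}(K_T/K)$ is $\nu^{-1}\sum_{\mathfrak p}\gamma_i(\mathfrak p)\tau_{\mathfrak p}$.*

*Proof.* Write $\lambda_i=\sum_{j,\sigma} A_{ij}(\sigma)\,\sigma b_j$. Test the symmetry of $\lambda$ against the invariant forms supported on the orbit of $b_i\wedge\sigma b_j$. This gives $A_{ij}(\sigma)=A_{ji}^*(\sigma)$, unless $i=j$ and $\sigma$ is exceptional.

Apply lemma 4.1 for $j=1,\dots,r$ in turn, enlarging $T$ each time, to obtain $a_j$ and the primes $\mathfrak q_{js}$. Take $D=A_{jj}$ and $\gamma=\gamma_j$ on $T_K$. For $i<j$, take $\gamma(\sigma^{-1}\mathfrak q_{is})=A_{ij}(\sigma)$.

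For $i<j$, evaluate $\kappa_{\sigma a_i}$ on the Frobenius of $\mathfrak q_{js}$, using assertion 4 of that lemma. We obtain $[\sigma a_i,\mathfrak q_{js}]=A_{ij}(\sigma^{-1})$, that is, $[a_i,\sigma^{-1}\mathfrak q_{js}]=A_{ji}(\sigma)$. Hence
$$[a_j,\sigma^{-1}\mathfrak q_{is}]=A_{ij}(\sigma)$$
in all cases, except when $i=j$ and $\sigma$ is exceptional.

Put $\xi=\mathrm{cor}_{K/k}\big(\sum_j\kappa_{a_j}b_j\big)$. Assertions 1–3 follow from the double coset formula, and assertion 4 from lemma 4.1. ∎

### 4.2. Second part: lifting

Let $\rho:\Pi\to H$ be a Scholz homomorphism. We call it *controlled* if $\Sigma$ is disjoint from $S$ and consists of a bounded number of small primes. A *Scholz lift* of $\rho$ is required to keep the primes of $\Sigma$ and their characters $t_v$.

Adding a bounded number of small primes to $S$ replaces $Z$ by at most a bounded power of $Z$. We do this freely.

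**Proposition 4.3.** *Let $X\to H$ be an epimorphism of finite groups of bounded order whose kernel is an abelian $\ell$-group, and let $m$ be large. Let $\rho:\Pi\to H$ be controlled and unobstructed. For each $v\in S$, choose an unramified lift of $\rho|_{\Pi_v}$ to $X$. Then $\rho$ has a controlled Scholz lift to $X$ that is conjugate to the chosen lift at each $v\in S$.*

*Proof.* Choose $F$ mapping onto $X$, and form $M$ and $\mathcal G$ as in §3.3. Then $X$ is a quotient of some $\mathcal G_{e_0}$. We may therefore assume that $X=\mathcal G_{e_0}$, with kernel $V=M/e_0M$.

By lemma 3.3(b), there is $e\ge e_0$ such that every invariant form on $M$ comes from a $2$-cocycle on $\mathcal G_e\times\Gamma$. Fix such cocycles, vanishing on $\Gamma$. Put $A=M/eM$.

Let $K$ be the field cut out by $\Pi\to H\times\Gamma_{m^2}$. Let $T$ consist of $S$, $\Sigma$ and the bad places.

*Step 1: a lift with a few additional ramified primes.* Choose a local lift of $\rho$ to $\mathcal G_e$ at every place. Take it trivial at the bad places, factoring through $t_v$ for $v\in\Sigma$, and unramified elsewhere. On $S$, let it lift the given one.

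Let $\epsilon\in Z^2(H,A)$ describe the extension $\mathcal G_e$, with its sign chosen so that lifts of $\rho$ correspond to $1$-cochains $c$ with $dc=\rho^*\epsilon$. The local lifts give cochains $c_v$. They vanish at the bad places and come from $P_v$ at the others.

Let $\psi\in Z^1(H\times\Gamma_{m^2},A^\vee)$. Then $\epsilon\cup\psi\in\mathcal H(H)$, because $\epsilon$ becomes a coboundary on $F$. We may compute its invariant with $s_v=c_v\cup\psi$. As $\rho$ is unobstructed,
$$\sum_v\mathrm{inv}_v(c_v\cup\psi-B)=0\quad\text{whenever } dB=\rho^*\epsilon\cup\psi.\tag{3}$$

An everywhere locally trivial class in $H^1(k,A^\vee)$ is inflated from $\mathrm{Gal}(K/k)$, by the Tchebotarev theorem. For such a class, the left side of (3) is, up to sign, its Poitou–Tate pairing with $\rho^*\epsilon$; see the explicit description in [Mi, I §4]. This pairing is perfect, so $\rho^*\epsilon=dc$ for a global cochain $c$.

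Put $\xi_v=c_v-c$ and $\Lambda(\psi)=\sum_v\mathrm{inv}_v(\xi_v\cup\psi)$ for $\psi\in Y_T$. By (3) with $B=c\cup\psi$, the character $\Lambda$ vanishes on the kernel of the restriction map
$$Y_T\to\mathrm{Hom}(\mathrm{Gal}(K_T/K),A^\vee).$$
So $\Lambda(\psi)=\sum_{j=1}^{r_0}\langle w_j,\psi(g_j)\rangle$, where $w_1,\dots,w_{r_0}$ is a basis of $A$ and the $g_j$ lie in $\mathrm{Gal}(K_T/K)$.

Choose new primes $\mathfrak p_j$ with Frobenius $g_j$. At the prime below $\mathfrak p_j$, add $\mp\kappa\,w_j$ to $\xi_v$. This cancels $\Lambda$, and (PT) provides a cocycle by which to modify $c$. We obtain a lift $\rho_0:\Pi\to\mathcal G_e$ that is conjugate to the chosen lifts on $T$. Outside $T$, it ramifies only below the $\mathfrak p_j$.

Write $\rho_0=\kappa\,u_j+\mathrm{ur}\,u_j'$ at $\mathfrak p_j$. It remains to remove the terms $u_j'$.

*Step 2: a reciprocity relation.* Let $\varphi$ be an invariant form on $V$, viewed as a form on $M$. Pull back the corresponding cocycle on $\mathcal G_e\times\Gamma$ by $(\rho_0,\chi)$. The resulting Brauer class is trivial at the bad places. By lemma 3.2, it is also trivial at all good primes other than those below the $\mathfrak p_j$. The reciprocity law and (2) give
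$$\sum_j\varphi(u_j\wedge u_j')=0.\tag{4}$$
From now on we regard $\rho_0$ as a map to $X$, and $u_j,u'_j$ as elements of $V$.

*Step 3: correction.* Repeat step 1, imposing in addition the trivial local lift at the primes below the $\mathfrak p_j$. Let $K'$ be the compositum of $K$ with the field cut out by this second lift. Enlarge $T$ by the auxiliary primes of both constructions, so that $(K',T)$ is admissible. The primes below the $\mathfrak p_j$ split completely in $K'$; extend each $\mathfrak p_j$ to $K'$. By lemma 3.3(c), the exceptional elements of $\Delta=\mathrm{Gal}(K'/k)$ act trivially on $V$.

Take $L=(\mathbb Z/e)[\Delta]^{2r_0}$. Map it onto $V$ by sending $b_j$ to $-u_j'$ for $j\le r_0$, and the remaining $b_j$ to generators of $V$. Let $L_0$ be the kernel, and set $u_j=0$ for $j>r_0$.

We claim that there is a symmetric $\lambda$ such that $\lambda_j$ maps to $-\nu^{-1}u_j$ for all $j$. The tuples with these images form a coset $\lambda^0+L_0^{2r_0}$. By duality of finite abelian groups, it suffices to show that $\varphi[\lambda^0]=0$ for every $\varphi\in\Phi^\Delta$ that kills all the $b_j\wedge L_0$. By invariance such a form kills $L\wedge L_0$, so it descends to an invariant form on $V$. The claim now follows from (4).

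Apply proposition 4.2 to $(K',T)$ and $\lambda$. Take $\gamma_j$ to be the indicator function of $\mathfrak p_j$ for $j\le r_0$, and $\gamma_j=0$ otherwise. Let $x$ be a cocycle representing the image of $\xi$ in $H^1(k,V)$. The lift $x\rho_0$ behaves as follows.

- At the places of $T$ other than those below the $\mathfrak p_j$, it is conjugate to $\rho_0$.
- At $\mathfrak p_j$ we have $x=-\mathrm{ur}\,u_j'$, so the lift is $\kappa\,u_j$.
- At $\mathfrak q_{js}$ we have $\rho_0=\mathrm{ur}\,\nu^{-1}u_j$, by assertion 4 of the proposition. This cancels the image of $\mathrm{ur}\,\lambda_j$. The lift is therefore $\kappa+i\,\mathrm{ur}$ times the image of $b_j$, for some integer $i$.

Each character $\kappa+i\,\mathrm{ur}$ lifts to an epimorphism onto $\mathbb Z/m$, because the local field contains $\mu_m$. So $x\rho_0$ is a controlled Scholz lift. ∎

### 4.3. Third part: removing the obstruction

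**Proposition 4.4.** *In proposition 4.3, the lift can be chosen unobstructed.*

*Proof.* Use the notation of §3.4 with $H'=X$. For each $\boldsymbol\omega\in\mathcal A$, fix $\Omega$, $\theta$, $\beta$ and $\varphi=\varphi_{\boldsymbol\omega}$ as there.

Choose $e$ large enough that all these cochains, and the cohomological identities defining the classes $\Omega$, descend to the level where $M$ and $\mathbf L$ are reduced modulo $e$. We also require that $X$ be a quotient of $\mathcal G_e$. Finally, if a class of $\mathcal H$ becomes inflated from $\mathcal H(H)$ on $\mathcal G\times\Gamma$, we require that it already be so on $\mathcal G_e\times\Gamma$.

Take $e$ and $m$ large enough that the cochains factor through $\Gamma_m$, and that $Q_0$ is a quotient of
$$\Delta=\mathcal G_e^{[n]}\times\Gamma_{m^2}.$$

*Step 1: lifts with the same invariant.* Put $n'=n|\mathcal H|$. For each element $u$ of $(M/eM)^{n'}$, add to $S$ a small prime outside $\Sigma$ at which $\Pi\to H\times\Gamma_{m^2}$ is trivial, and impose the Frobenius $u$ there. At the original primes of $S$, lift the given conditions to $\mathcal G_e$ and impose them in every coordinate.

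Apply proposition 4.3 to $\mathcal G_e^{[n']}\to H$. The added primes ensure that the lift, together with $\chi$, maps onto $\mathcal G_e^{[n']}\times\Gamma_{m^2}$.

Each of the $n'$ coordinates defines a character of $\mathcal H$. So $n$ of them, say $\rho_1,\dots,\rho_n$, define the same character $\iota_0$. Put $\boldsymbol\rho=(\rho_1,\dots,\rho_n)$. Let $K$ be the field cut out by the epimorphism $\Pi\to\Delta$ that it defines. Let $T$ consist of the enlarged set $S$, the bad places, and the set $\Sigma$ of $\boldsymbol\rho$.

*Step 2: the effect of a twist.* Let $L=(\mathbb Z/e)[\Delta]^r$. It maps onto $\mathbf L/e\mathbf L$, and hence onto $M/eM$; let $L_0$ be the kernel of the latter map. Pull $\beta$ and $\varphi$ back along $L\to\mathbf L/e\mathbf L$. By lemma 3.5, $\varphi\in\Phi$.

Let $\mathcal L$ be the group of symmetric elements of $L_0^r$. For $\lambda\in\mathcal L$, apply proposition 4.2 with all $\gamma_j=0$. Represent $\xi$ by a cocycle, and let $x$ be its image in $M/eM$.

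At $\mathfrak q_{js}$, the map $\boldsymbol\rho$ is trivial and $x=(\kappa+i\,\mathrm{ur})w_j$ for some integer $i$. Hence $(x,\boldsymbol\rho)$ is a controlled Scholz homomorphism to $(M/eM)\rtimes\mathcal G_e^{[n]}$. Each $x\rho_i$ is a Scholz lift of $\rho$, with the same local behavior as $\rho_i$ on $T$. We claim that
$$\sum_iI(x\rho_i,\omega_i)=\iota_0\Big(\sum_i\omega_i\Big)\mp\nu\,\varphi_{\boldsymbol\omega}[\lambda]\qquad(\boldsymbol\omega\in\mathcal A).\tag{5}$$

By functoriality, this amounts to $I((x,\boldsymbol\rho),\Omega)=\mp\nu\varphi[\lambda]$. To compute this invariant, take for $B$ the pull-back of $\beta$ by the homomorphism $(\xi,\boldsymbol\rho,\chi)$. There are three kinds of places.

*Good primes not below any $\mathfrak q_{js}$.* The homomorphism $(\xi,\boldsymbol\rho,\chi)$ factors through $P_v$. Indeed, for $v\in\Sigma$ it is conjugate to $(0,\boldsymbol\rho,\chi)$ by an element of $L$, and otherwise it is unramified. We may take $s_v=B|_{\Pi_v}$, so the local term is zero.

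*Bad places.* Here the homomorphism is the conjugate of $\chi:\Pi_v\to\Gamma$ by some $l\in L$. Let $u\in M$ lift the image of $l$. By (1) and $\beta|_\Gamma=0$, the cocycle $B|_{\Pi_v}$ is cohomologous to the pull-back of $h_u\Omega|_\Gamma$.

The classes $\omega_i$ lie in $\mathcal H$. So $\Omega$ becomes a coboundary $d\eta$ on $\widehat{\mathbb Z}\times\Gamma$, where $1\in\widehat{\mathbb Z}$ maps to $u$. This generator is central and acts trivially on $\mu$, so (1) gives $h_u\Omega=-dh_u\eta$. The local term is zero.

*The prime below $\mathfrak q_{js}$.* We may take $s_v=0$, since $\Omega$ vanishes on $M\times\Gamma(m)$. By (2) and $\varphi\in\Phi$, the local term is $\mp\varphi(b_j\wedge\lambda_j)$. Computing at a conjugate of $\mathfrak q_{js}$ gives the same value, because $g\varphi-\varphi=\theta(g)$ vanishes on $L\wedge L_0$.

Summing these terms proves (5).

*Step 3: which variations occur.* By (5), each $\lambda\in\mathcal L$ defines a character $\boldsymbol\omega\mapsto\mp\nu\varphi_{\boldsymbol\omega}[\lambda]$ of $\mathcal A$. This character depends additively on $\lambda$. Suppose that $\boldsymbol\omega$ is killed by all these characters. Since $\nu$ is prime to $\ell$, we have $\varphi[\lambda]=0$ on $\mathcal L$.

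By definition, $\mathcal L$ is the annihilator of $\Phi^\Delta$ in $L_0^r$. By duality, there is $\varphi_0\in\Phi^\Delta$ such that $\varphi-\varphi_0$ kills every $b_j\wedge L_0$. We also have
$$g(\varphi-\varphi_0)-(\varphi-\varphi_0)=\theta(g),$$
and $\theta(g)$ kills $L\wedge L_0$. Therefore $\varphi-\varphi_0$ kills all of $L\wedge L_0$ and descends to $M/eM$. This shows that $\theta$ is a coboundary.

By lemma 3.4, all the $\omega_i$ lie in $\mathcal H_1$, and $\sum\omega_i$ becomes inflated from $\mathcal H(H)$. Since $\rho$ is unobstructed, $\iota_0(\sum\omega_i)=0$.

*Step 4: conclusion.* Let $\iota_1,\dots,\iota_n$ be the list of all characters of $\mathcal H$ that are trivial on $\mathcal H_1$. By step 3, the character
$$\boldsymbol\omega\longmapsto\sum_i\iota_i(\omega_i)-\iota_0\Big(\sum_i\omega_i\Big)$$
vanishes on the common kernel of the characters defined by $\mathcal L$. It is therefore defined by some $\lambda\in\mathcal L$. For this $\lambda$, formula (5) reads
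$$\sum_i\big(I(x\rho_i,\omega_i)-\iota_i(\omega_i)\big)=0\qquad(\boldsymbol\omega\in\mathcal A).$$

Take $\boldsymbol\omega$ with entries $\omega$ and $-\omega$ in two positions, and $0$ elsewhere. This shows that the character $\iota=I(x\rho_i,\cdot)-\iota_i$ does not depend on $i$. Next take $\boldsymbol\omega$ with a single non-zero entry, lying in $\mathcal H_1$. This shows that $\iota$ is trivial on $\mathcal H_1$.

Hence $\iota=-\iota_i$ for some $i$, and for this index $I(x\rho_i,\cdot)=0$ on $\mathcal H$.

Compose $x\rho_i$ with $\mathcal G_e\to X$. The result is a controlled Scholz lift of $\rho$ with invariant zero and the required behavior on $S$. The primes added in step 1 show that, together with $\chi$, it maps onto $X\times\Gamma_{m^2}$. ∎

### 4.4. End of the proof

A chief series of $G$ gives epimorphisms
$$G=H_t\to H_{t-1}\to\dots\to H_0=1,$$
each with an elementary abelian kernel. Choose $m$ large enough for proposition 4.4 to apply at each step. This is possible because the groups and cochains that impose lower bounds on $m$ were chosen independently of $m$ and $S$.

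The trivial homomorphism $\Pi\to H_0$ is controlled and unobstructed, since $\mathcal H(H_0)=0$. Suppose that we have reached $H_j$, with Frobenius at each $v\in S$ conjugate to the image of $g_v$. Lift each of these Frobenius elements to a conjugate of the image of $g_v$ in $H_{j+1}$, and apply proposition 4.4.

After $t$ steps we obtain a controlled Scholz epimorphism $\Pi\to G$ with the required Frobenius classes. Its field $E$ is totally split at the bad places. Over $k$, it is ramified only at a bounded number of small primes, and the ramification is tame. Hence $|d_E|$ is small. ∎
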